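\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cush}{\mathfrak{S}_{\ell+1/2}}
\newcommand{\he}{\mathfrak{T}_{p^2}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\DeclareMathOperator{\ee}{e}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The exact order of the number of sign changes]{Sign changes of Fourier coefficients of cusp forms of half-integral weight: the exact order of magnitude}
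\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the first $x$ Fourier coefficients of any nonzero real cusp form of half-integral weight on $\Gamma_0(4)$ change sign $\gg x$ times. In particular, each sign occurs on a set of positive lower density. At arbitrary level, the same holds for a real form orthogonal to the unary theta series as soon as a positive proportion of its coefficients are nonzero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Let $\ell\geq1$, let $N$ be a multiple of $4$ and let $\chi$ be a real character modulo $N$. We write $\cush(N,\chi)$ for the space of cusp forms of weight $\ell+1/2$, level $N$ and character $\chi$, and $\cush$ when $N=4$ and $\chi$ is trivial. A form in this space has an expansion
\[
\f(z)=\sum_{n\geq1}\wh\f(n)\ee(nz),\qquad \wh\f(n)=\lambda_\f(n)n^{\ell/2-1/4},
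\]
with $\ee(z)=\exp(2\pi\ic z)$. We call $\f$ \emph{real} if all its coefficients are real. In that case we put
\[
\cN_\f^{\pm}(x)=\#\{n\leq x\colon \pm\lambda_\f(n)>0\},
\]
and we let $\cS_\f(x)$ be the number of sign changes of $(\lambda_\f(n))_{n\leq x}$ after the zero terms have been deleted.

Bruinier \& Kohnen \cite{BK} conjectured that $\cN_\f^+(x)\sim\cN_\f^-(x)$. One also expects all three counting functions to have order $x$. For Hecke eigenforms in $\cush$, Hulse, K\i ral, Kuan \& Lim \cite{HKKL} found infinitely many sign changes at squarefree indices. Lau, Royer \& Wu \cite{LRW} obtained there $x^{2/3-\varepsilon}$ terms of each sign and $x^{1/15-\varepsilon}$ sign changes, and the exponent $1/15$ was raised to $2/9$ in \cite{JLLRW}. For eigenforms in Kohnen's plus space, Lester \& Radziwi\l\l\ \cite{LR} proved
\[
\cN_\f^\pm(x)\gg x/\log x,\qquad \cS_\f(x)\gg x^{1-\varepsilon},
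\]
and they reached $\cS_\f(x)\gg x$ under the Generalized Riemann Hypothesis for modular $L$-functions. Their sign changes occur at fundamental discriminants. The bound $x^{1-\varepsilon}$ was extended to forms that are not eigenforms by J\"a\"asaari, Lester \& Saha \cite{JLS}, and to all levels by Das \& Sarkar \cite{DS}. In integral weight the exact order is known \cite{MR,DS}.

We determine the exact order for every form of level $4$.

\begin{thm}\label{thm1}
Let $\f\in\cush$ be real and nonzero. For all $x\geq x_0(\f)$, we have
\[
\cS_\f(x)\gg_\f x,\qquad \cN_\f^+(x)\gg_\f x,\qquad \cN_\f^-(x)\gg_\f x.
\]
\end{thm}

\begin{rem}
As far as we know, the bound $\cS_\f(x)\gg x$ had not been proved unconditionally for any cusp form of half-integral weight. Theorem~\ref{thm1} gives the conjecture of Bruinier \& Kohnen up to constants, that is $\cN_\f^+(x)\asymp\cN_\f^-(x)$. We do not prove the asymptotic equality. Moreover, our counting functions involve all indices, and the proof uses indices with a square factor. It does not give $\gg x$ sign changes at squarefree indices alone.
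\end{rem}

The proof has two parts. The first is valid at every level, and shows that vanishing is the only obstruction.

\begin{thm}\label{thm2}
Let $\f\in\cush(N,\chi)$ be real, and orthogonal to the unary theta series if $\ell=1$. If the integers $n$ with $\lambda_\f(n)\neq0$ have positive lower density, then $\cS_\f(x)\gg_\f x$ for all $x\geq x_0(\f)$.
\end{thm}

\begin{rem}
For odd $d\geq5$, Wang \cite[Theorem 1.1]{Wang} proved that the nonzero coefficients of $\prod_{n\geq1}(1-X^n)^d$ have positive lower density. By Theorem~\ref{thm2} applied to $\eta(24z)^d$, the first $x$ coefficients change sign $\gg_d x$ times.
\end{rem}

The second part supplies nonzero coefficients at level $4$. For an odd prime $p\nmid a$, define $[a/p]\in\F_2$ by $\leg ap=(-1)^{[a/p]}$. To an odd squarefree integer $t=p_1\cdots p_n>1$ we attach the matrix $\Lambda$ with entries
\[
\Lambda_{ij}=[p_j/p_i]\quad(i\neq j),\qquad \Lambda_{ii}=\sum_{j\neq i}\Lambda_{ij}.
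\]
The \emph{R\'edei determinant} $R(t)\in\F_2$ is the determinant of the matrix obtained by replacing one column of $\Lambda$ with $([2/p_i])_{i\leq n}$. The choice of the column does not matter, since the columns of $\Lambda$ add up to $0$.

\begin{thm}\label{thm3}
Let $\g\in\cush$ be a nonzero eigenform of the Hecke operators $\he$ for all odd $p$. There exist $b\in\{3,5\}$ and $e\in\{0,1\}$ such that $\wh\g(4^et)\neq0$ for every squarefree $t\equiv b\pmod 8$ with $R(t)=1$. These integers $t$ have positive lower density.
\end{thm}

\subsection{Methods}

The works \cite{LRW,LR,JLS,DS} detect a sign change by comparing $\lvert\sum\lambda_\f(n)\rvert$ with $\sum\lvert\lambda_\f(n)\rvert$ on a short interval. This requires control of the size of the coefficients, which is where the Riemann Hypothesis enters in \cite{LR}. We use no lower bound for that size.

Theorem~\ref{thm2} rests on a recurrence phenomenon. For every large prime $p$, there are exponents $k$ such that
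\[
\lambda_\f(np^{2k})\approx \pm\leg np\,p^{-1/2}\lambda_\f(n)\qquad(p\nmid n),
\]
with a sign independent of $n$ (see Lemma~\ref{lem_twist}). Thus the sequence contains a dilated approximate copy of its own quadratic twist. Two neighbouring coefficients with the same sign and opposite Legendre symbols then produce a sign change in the copy. The Hecke relations were used to produce both signs within one square class in \cite{BK} and \cite[Theorem 3]{LR}. Here we use their dependence on the square class to interlace the signs.

Theorem~\ref{thm3} is proved $2$-adically. The passage to integral weight through $\theta\equiv1\pmod 2$ is due to Ono \& Skinner \cite{OS}. The rule for merging two primes comes from OpenAI \cite{OA} and Burungale \& Tian \cite{BT}. Our closest model is the work of Wang \cite{Wang} on forms with an eta multiplier. We take from it the plan of dividing by $2$ for each prime factor by means of a congruence modulo $8$, the rules of \S\ref{ssec_redei} in a slightly different form, and their uniqueness argument. Wang's spaces do not include $\cush$: they detect twists of newforms of level $6$, and twists of newforms of level $2$ by discriminants of sign $(-1)^{\ell+1}$. We need levels $1$ and $2$ with the sign $(-1)^\ell$, so we prove the divisibility and the rules in full. For the form of weight $13/2$ in the plus space, a positive proportion of nonzero coefficients was already known from Kohnen \cite{Koh99}.

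Section~\ref{sec_background} collects the tools. Theorem~\ref{thm2} is proved in Section~\ref{sec_thm2}, and Theorems~\ref{thm3} and~\ref{thm1} in Section~\ref{sec_thm3}.

\section{Background}\label{sec_background}

\subsection{Modular forms of half-integral weight}\label{ssec_half}

Our reference is \cite{Shi}. For $p\nmid N$, put $\chi_n(p)=\chi(p)\leg{(-1)^\ell n}{p}$. The Hecke operator $\he$ is given by
\begin{equation}\label{eq_hecke}
\wh{\he\f}(n)=\wh\f(p^2n)+\chi_n(p)p^{\ell-1}\wh\f(n)+p^{2\ell-1}\wh\f(n/p^2),
\end{equation}
where a coefficient with a nonintegral index is $0$. These operators commute and are self-adjoint. By an \emph{eigenform} we mean a common eigenvector for all $p\nmid N$, orthogonal to the unary theta series if $\ell=1$.

The eigenvalues $w_p$ of an eigenform are those of a cusp form of weight $2\ell$ and trivial character \cite{Shi,Niwa,Cipra}. For $\cush$, this cusp form can be taken on $\Gamma_0(2)$. Deligne's bound gives $\lvert w_p\rvert\leq2p^{\ell-1/2}$. The $w_p$ lie in a fixed number field, which contains $\sqrt p$ for only finitely many $p$. Hence, for all large $p$,
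\begin{equation}\label{eq_angle}
w_p=2p^{\ell-1/2}\cos\vartheta_p\qquad\text{with}\quad 0<\vartheta_p<\pi.
\end{equation}

Let $U_d$ and $V_d$ replace $\wh\f(n)$ by $\wh\f(dn)$ and $\wh\f(n/d)$ respectively. For odd $d$, they map $\cush(N,\chi)$ to $\cush(Nd,\chi\leg{4d}{\cdot})$. The operator $U_4$ preserves $\cush$ and commutes with the $\he$. Twisting by a real character modulo $m$ maps $\cush(N,\chi)$ to $\cush(Nm^2,\chi)$. We may therefore restrict a Fourier expansion to an odd class modulo $8$, to the integers prime to a given integer, or to the nonresidues modulo an odd prime.

\begin{lem}\label{lem_class}
If $\g\in\cush$ is an eigenform, then $\g$ or $U_4\g$ has a nonzero coefficient at an index congruent to $3$ or $5$ modulo $8$.
\end{lem}

\begin{proof}
Put $\kappa=2\ell+1$ and $\theta(z)=\sum_{n\in\Z}\ee(n^2z)$. Let $\g_b$ be the part of the expansion of $\g$ with $n\equiv b\pmod 8$, and assume that $\g_3=\g_5=0$.

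For $c\in\{4,8\}$ and odd $j$, the matrix $\bigl(\begin{smallmatrix}j&(j^2-1)/c\\ c&j\end{smallmatrix}\bigr)\in\Gamma_0(4)$ sends $-j/c-1/(c^2z)$ to $j/c+z$. The quotient $\theta(j/c+z)/\theta(-j/c-1/(c^2z))$ is thus a constant multiple of $(-2\ic z)^{-1/2}$. Letting $z\to0$ shows that the constant is $c^{-1}\sum_{u\bmod c}\ee(ju^2/c)$, which equals $\ee(j/8)/2$ for $c=8$. Since $\g/\theta^\kappa$ is invariant, we find with $z'=-1/(64z)$ that
\[
\g(j/8+z)=\ee(\kappa j/8)(-8\ic z)^{-\kappa/2}\g(-j/8+z').
\]
We multiply by $\ee(-bj/8)$ and sum over the odd $j$ modulo $8$. This gives
\begin{equation}\label{eq_eight}
(\g_b-\g_{b+4})(z)=(-8\ic z)^{-\kappa/2}(\g_{\kappa-b}-\g_{\kappa-b+4})(z').
\end{equation}
The case $c=4$ shows that
\[
\g(1/4+z)-\g(-1/4+z)=2\ic(\g_1-\g_7)(z)
\]
is $(-8\ic z)^{-\kappa/2}$ times a power series in $\ee(4z')$. Comparing with \eqref{eq_eight} for $b=1$ and $b=7$, we get $\g_2=\g_6=0$. Then \eqref{eq_eight} gives $\g_{\kappa-2}=\g_{\kappa+2}=0$. So $\g$ lies in the plus space.

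It follows that $\g$ corresponds to an eigenform $F$ of level $1$ and weight $2\ell$. For a fundamental discriminant $D$ of sign $(-1)^\ell$, the coefficient $\wh\g(\lvert D\rvert)$ vanishes if and only if the central value of the twist of $F$ by $D$ does \cite{KZ}. All these twists have root number $+1$. By \cite[Theorem B]{FH}, there is such a $D$ with nonzero central value in any prescribed class of $\Q_2^\times/\Q_2^{\times2}$. For the class of $3(-1)^\ell$, we have $\lvert D\rvert\in\{t,4t\}$ with $t\equiv3\pmod 8$.
\end{proof}

\subsection{Reduction modulo $2$}

Fix an isomorphism $\mathbb{C}\simeq\ov\Q_2$ and let $v$ be the valuation with $v(2)=1$. We call $a$ \emph{integral} if $v(a)\geq0$, and we then write $\ov a$ for its image in the residue field $\F=\ov\F_2$. The space $\cush$ has a basis with coefficients in $\Z$. Hence the valuations of the coefficients of one of its forms lie in a discrete set that is bounded below.

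\begin{lem}\label{lem_hatada}
The eigenvalues of an eigenform in $\cush$ satisfy $v(w_p-p-1)\geq3$ for every odd prime $p$.
\end{lem}

\begin{proof}
The $w_p$ belong to a newform of weight $2\ell$ and level $1$ or $2$. In level $1$, the congruence is a theorem of Hatada \cite{Hat}. A newform of level $2$ has $U_2$-eigenvalue $\pm2^{\ell-1}$, so it defines a point of slope $\ell-1$ on the $2$-adic eigencurve of tame level $1$ \cite{Buz}. This point is a limit of points with the same slope and with even integral weights $k\to\infty$. For large $k$, these points are classical forms on $\Gamma_0(2)$ by Coleman's criterion \cite{Col}. Their slope is not $0$, $k/2-1$ or $k-1$, so they come from cusp forms of level $1$. The congruence passes to the limit.
\end{proof}

Let $k\geq2$, let $M$ be even and let $\psi$ be a real character modulo $M$. Denote by $\ov S(M)$ the space of reductions of the forms in $S_k(\Gamma_0(M),\psi)$ with integral coefficients. For a prime $q\nmid M$, the Hecke operator $T_q$ acts on this space as $U_q+V_q$. Let $G=\operatorname{Gal}(\ov\Q/\Q)$.

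\begin{lem}\label{lem_galois}
There is a map $T\colon G\to\operatorname{End}\ov S(M)$ which factors through a finite extension unramified at the primes not dividing $M$, and satisfies $T(\mathrm{Frob}_q)=T_q$ for $q\nmid M$. It vanishes at complex conjugation, and
\begin{equation}\label{eq_trace}
T(\sigma\rho^2)+T(\sigma)=T(\sigma\rho)T(\rho)\qquad(\sigma,\rho\in G).
\end{equation}
Suppose that an odd prime $p$ divides $M$ exactly once and that $\psi$ is unramified at $p$. In a decomposition group at $p$, let $\phi$ be any lift of Frobenius and let $\tau$ be an inertia element. Then, for $\sigma\in G$,
\begin{gather}
T(\sigma\tau\phi)+T(\sigma\phi)=\bigl(T(\sigma\tau)+T(\sigma)\bigr)U_p,\label{eq_inertia}\\
T(\phi)U_p=U_p^2+1.\label{eq_frob}
\end{gather}
\end{lem}

\begin{proof}
Let $T(\sigma)$ act on the part of $S_k(\Gamma_0(M),\psi)$ belonging to a newform $F$ by the trace of $\sigma$ in Deligne's $2$-adic representation attached to $F$. By Chebotarev's theorem, $T(\sigma)$ lies in the $\Z_2$-algebra generated by the $T_q$. It therefore acts on $\ov S(M)$. The representations are odd and their common determinant has values in $\Z_2^\times$. This gives the vanishing at complex conjugation, and \eqref{eq_trace} by the Cayley--Hamilton theorem.

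The last two formulas are the reductions of
\[
T(\sigma\tau\phi)-T(\sigma\phi)=\bigl(T(\sigma\tau)-T(\sigma)\bigr)U_p,\qquad
T(\phi)U_p=U_p^2\pm p^{k-1},
\]
the sign being the value at $p$ of the primitive character attached to $\psi$. We check these for each $F$. If $p$ does not divide the level of $F$, then $\tau$ acts trivially, and the second formula is the usual equation for $U_p$ on oldforms. Otherwise $U_p$ is the scalar $\wh F(p)$. By the theorem of Langlands and Carayol \cite{Car}, there is then a basis in which $\tau$ and $\phi$ act as
\[
\begin{pmatrix}1&*\\0&1\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}p\wh F(p)&*\\0&\wh F(p)\end{pmatrix}.
\]
Hence $(\tau-1)\phi=\wh F(p)(\tau-1)$, and both formulas follow.
\end{proof}

\subsection{The R\'edei determinant}\label{ssec_redei}

From now on, $t$ is odd and squarefree. For $a$ and $a'$ prime to $2t$, we write $a\sim_ta'$ if $aa'$ is a square modulo $8t$. We consider four rules for a function $A$ from the odd squarefree integers greater than $1$ to $\F$. In them, $p,q,q',q''$ are primes not dividing $2t$, and $q,q'\neq p$.
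\begin{enumerate}
\item[(R0)] $A(tq)=A(tq')$ if $q\sim_tq'$.
\item[(R1)] $A(tq)=0$ if $q\sim_t\pm1$.
\item[(R2)] $A(tpq)+A(tpq')=A(tq'')$ if $q\sim_tq'$, $\leg qp=-\leg{q'}p$ and $q''\sim_tpq$.
\item[(R3)] $A(tpq)=0$ if $t>1$, $q\sim_tp$ and $\leg tp=1$.
\end{enumerate}
The next lemma is a variant of \cite[Lemma 2.5]{Wang}.

\begin{lem}\label{lem_unique}
Let $b\in\{3,5\}$. If $A$ satisfies the four rules, there is $\alpha\in\F$ such that $A(t)=\alpha R(t)$ for all $t\equiv b\pmod 8$.
\end{lem}

\begin{proof}
We first check that $R$ satisfies the rules. Quadratic reciprocity gives (R0). In (R1), the row of $q$ is zero. For the other two, take $p_1=p$ and $p_2=q$, and replace the first column of $\Lambda$. In (R3), the columns of index at least $3$ add up to $0$. In (R2), passing from $q$ to $q'$ adds the vector $(1,1,0,\dots,0)$ to the second column. So $R(tpq)+R(tpq')$ is the determinant with this vector as second column. Add the second row to the first and expand along the second column. The remaining minor is $R(tq'')$.

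By (R0), $A$ takes a constant value $\alpha$ on the primes $q\equiv b\pmod 8$, and $R(q)=1$ for these primes. Put $B=A-\alpha R$. Suppose that $B(u)\neq0$ for some $u\equiv b\pmod 8$, and choose $u$ with the least number $n\geq2$ of prime factors.

We may replace a prime factor $q$ of $u$ by any new prime in the same class modulo $8$ without changing $B(u)$. Indeed, Dirichlet's theorem lets us alter the symbols $\leg qp$, for $p\mid u/q$, one at a time. Each step preserves $B$ by (R2) and the minimality of $n$, and we finish with (R0).

If some prime factor of $u$ is $\pm1$ modulo $8$, such a replacement and (R1) give $B(u)=0$. Otherwise all the factors are $3$ or $5$ modulo $8$. Then $n$ is odd, so $n\geq3$ and $u=tpq$ with $t>1$ and $p\equiv q\pmod 8$. We replace $p$ so that $\leg tp=1$, and then $q$ so that $q\sim_tp$. Now (R3) gives $B(u)=0$. Both cases are contradictory.
\end{proof}

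\begin{lem}\label{lem_density}
For $b\in\{3,5\}$, the squarefree integers $t\equiv b\pmod 8$ with $R(t)=1$ have positive lower density.
\end{lem}

\begin{proof}
To $t=p_1\cdots p_n$ attach the bits $s_i=[-1/p_i]$, $x_i=[2/p_i]$ and $\Lambda_{ij}$ for $i<j$. They determine $\Lambda$, because $\Lambda_{ij}+\Lambda_{ji}=s_is_j$ for $i\neq j$. We use the following statement \cite[Lemma 2.4]{Wang}. For each $n$, fix a property of these data that is invariant under permutations of the primes, and let $P_n$ be its probability when the bits are independent and uniform. Then the number of odd squarefree $t\in(1,x]$ with the property is
\[
\sum_{1<t\leq x}P_{\omega(t)}+o(x),
\]
where $\omega(t)$ is the number of prime factors of $t$. The integers with a bounded number of prime factors have density $0$. So it suffices to show that $\liminf P_n>0$ for our property.

Fix the $s_i$. Let $L$ be the matrix of size $m=n-1$ obtained by deleting the last row and column of $\Lambda$. Each diagonal entry contains its own bit $\Lambda_{in}$. Hence $L$ is a fixed matrix plus a uniform symmetric matrix, and $C=L+L^{\mathsf T}$ is a fixed alternating matrix. A subspace of dimension $d$ lies in $\ker L$ with probability $2^{-md+d(d-1)/2}$ if it is totally isotropic for $C$, and with probability $0$ otherwise.

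Let $X$ be the number of nonzero vectors in $\ker L$. Every vector is orthogonal for $C$ to at least half of $\F_2^m$. Sorting tuples of vectors by the dimension of their span, we obtain
\[
\E X\leq1,\qquad \E X(X-1)\geq1-o(1),\qquad \E X^3\leq1+8+8.
\]
The first bound gives $\E\max(X-1,0)\leq\Pr(X=0)$. By the Cauchy--Schwarz inequality,
\[
1-o(1)\leq\bigl(\E X(X-1)\bigr)^2\leq17\Pr(X=0).
\]
If $X=0$, then $R$ is a linear form in the $x_i$ whose coefficient of $x_n$ is $\det L=1$. The two forms $R$ and $\sum x_i$ then both equal $1$ with probability at least $1/4$. Finally, $t\equiv b\pmod 8$ means that $\sum x_i=1$ and $\sum s_i=(b-1)/2$. Thus $P_n\geq1/136-o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec_thm2}

Let $\f\in\cush(N,\chi)$ be real and nonzero, and orthogonal to the unary theta series if $\ell=1$. Write $\f=\f_1+\dots+\f_s$, where the $\f_i$ are eigenforms with distinct systems of eigenvalues, and put
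\[
W(n)=\sum_{i\leq s}\lvert\lambda_{\f_i}(n)\rvert.
\]
Since $\lvert\lambda_\f(n)\rvert\leq W(n)$, Theorem~\ref{thm2} is contained in the following statement.

\begin{prop}\label{prop_signs}
If the integers $n$ with $W(n)\neq0$ have positive lower density, then $\cS_\f(x)\gg_\f x$ for all large $x$.
\end{prop}

\subsection{A dilation that acts as a twist}

For an eigenform $\g$ and a prime $p\nmid N$, formula \eqref{eq_hecke} reads
\begin{equation}\label{eq_normalized}
\lambda_\g(p^2n)+\chi_n(p)p^{-1/2}\lambda_\g(n)+\lambda_\g(n/p^2)=w_pp^{1/2-\ell}\lambda_\g(n).
\end{equation}

\begin{lem}\label{lem_twist}
For every sufficiently large prime $p$ and every $\varepsilon>0$, there is $k\geq1$ such that
\[
\bigl\lvert\lambda_\f(np^{2k})-\chi_n(p)p^{-1/2}\lambda_\f(n)\bigr\rvert\leq\varepsilon W(n)
\qquad\text{whenever } p\nmid n.
\]
\end{lem}

\begin{proof}
Let $\vartheta_i\in(0,\pi)$ be the angle of $\f_i$ at $p$ given by \eqref{eq_angle}. For $p\nmid n$, induction on $k$ in \eqref{eq_normalized} gives
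\[
\lambda_{\f_i}(np^{2k})=
\frac{\sin((k+1)\vartheta_i)-\chi_n(p)p^{-1/2}\sin(k\vartheta_i)}{\sin\vartheta_i}\,\lambda_{\f_i}(n).
\]
By Dirichlet's approximation theorem, we can choose $k\geq1$ so that all the $(k+1)\vartheta_i$ are as close to $2\pi\Z$ as we wish. Then $\sin((k+1)\vartheta_i)$ is close to $0$ and $\sin(k\vartheta_i)$ is close to $-\sin\vartheta_i$. So we can bring the fraction within $\varepsilon$ of $\chi_n(p)p^{-1/2}$ for every $i$. Summing over $i$ gives the lemma.
\end{proof}

To read a sign from this lemma, we need $\lambda_\f(n)$ to be comparable with $W(n)$.

\begin{lem}\label{lem_dominant}
Under the hypothesis of Proposition~\ref{prop_signs}, there is $c>0$ such that the set
\[
\mathcal D=\{n\geq1\colon\lvert\lambda_\f(n)\rvert\geq cW(n)>0\}
\]
has positive lower density.
\end{lem}

\begin{proof}
Choose a squarefree $D$, prime to $N$, such that the eigenvalues at the primes $p\mid D$ separate the $\f_i$. Each $\f_i$ is then the image of $\f$ under a polynomial in the $\he$ with $p\mid D$. Call $n$ \emph{reduced} if $p^2\nmid n$ for all $p\mid D$. By \eqref{eq_hecke} and \eqref{eq_normalized}, there is an integer $J$ such that, uniformly for reduced $n$,
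\[
\max_{m\mid D^J}W(nm^2)\ll W(n)\ll\max_{m\mid D^J}\lvert\lambda_\f(nm^2)\rvert.
\]
If $c$ is small enough, every reduced $n$ with $W(n)\neq0$ therefore has a multiple $nm^2\in\mathcal D$ with $m\mid D^J$. Distinct $n$ give distinct multiples.

It remains to show that the number $Z(x)$ of reduced $n\leq x$ with $W(n)\neq0$ is $\gg x$. Every integer can be written as $nm^2$, with $n$ reduced and $m$ composed of primes dividing $D$. By \eqref{eq_normalized}, $W(nm^2)\neq0$ implies $W(n)\neq0$. For any integer $Y\geq1$, we separate the ranges $m\leq Y$ and $m>Y$ to get
\[
\#\{n\leq x\colon W(n)\neq0\}\leq YZ(x)+x/Y.
\]
A large fixed $Y$ gives the claim.
\end{proof}

\subsection{Counting the sign changes}

We now prove Proposition~\ref{prop_signs}. Choose $\delta>0$ such that $\mathcal D$ has at least $8\delta x$ elements up to $x$ for all large $x$. Fix $K$ with $2^{-K}\leq\delta$. Let $\mathcal P$ be a set of $K$ primes, so large that Lemma~\ref{lem_twist} applies to them and $\sum_{p\in\mathcal P}1/p\leq\delta$. Let $Q$ be their product.

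For $p\in\mathcal P$, let $k_p$ be the exponent given by Lemma~\ref{lem_twist} with $\varepsilon=cp^{-1/2}/2$. Then
\begin{equation}\label{eq_sign}
\sgn\lambda_\f(np^{2k_p})=\chi_n(p)\sgn\lambda_\f(n)\qquad(n\in\mathcal D,\ p\nmid n).
\end{equation}

Let $x$ be a large multiple of $Q$. At least $7\delta x$ elements of $\mathcal D\cap[1,x]$ are prime to $Q$. Among them we select a set $\mathcal E$ of at least $3\delta x$ elements on which $\lambda_\f$ has constant sign.

Cut $[1,x]$ into $x/Q$ blocks of $Q$ consecutive integers. Call a block \emph{mixed} if the vector $(\chi_n(p))_{p\in\mathcal P}$ is not constant on its intersection with $\mathcal E$. By the Chinese remainder theorem, each vector in $\{\pm1\}^K$ is attained at most $2^{-K}Q\leq\delta Q$ times in a block. The blocks that are not mixed thus contain at most $\delta x$ elements of $\mathcal E$ in total. So there are at least $2\delta x/Q$ mixed blocks.

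Consequently, there is a single $p\in\mathcal P$ for which at least $2\delta x/(KQ)$ blocks contain $n,n'\in\mathcal E$ with $\chi_n(p)=-\chi_{n'}(p)$. By \eqref{eq_sign},
\[
\lambda_\f(np^{2k_p})\lambda_\f(n'p^{2k_p})<0.
\]
The dilations of these blocks by $p^{2k_p}$ span disjoint intervals, and each interval contains a sign change. Therefore
\[
\cS_\f\Bigl(x\max_{p\in\mathcal P}p^{2k_p}\Bigr)\geq\frac{2\delta x}{KQ}.
\]
As $\cS_\f$ is nondecreasing, Proposition~\ref{prop_signs} and Theorem~\ref{thm2} follow.

\section{Proofs of Theorems~\ref{thm3} and~\ref{thm1}}\label{sec_thm3}

Let $\g\in\cush$ be an eigenform. By Lemma~\ref{lem_class}, we can choose $b\in\{3,5\}$ and $e\in\{0,1\}$ so that the sequence
\[
a(n)=\begin{cases}\wh\g(4^en)&\text{if } n\equiv b\pmod 8,\\0&\text{otherwise}\end{cases}
\]
is not identically zero. The $a(n)$ are the coefficients of a cusp form whose level is a power of $2$. For odd $p$, they satisfy
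\begin{equation}\label{eq_a}
a(p^2n)+\leg{(-1)^\ell n}{p}p^{\ell-1}a(n)+p^{2\ell-1}a(n/p^2)=w_pa(n).
\end{equation}
In particular, $v(a(tm^2))\geq v(a(t))$. Note also that $a(1)=0$.

\subsection{Varying one or two primes}

Let $\varpi\neq0$. We call the pair $(t,\varpi)$ \emph{admissible} if $a(tn)/\varpi$ is integral for every nonsquare $n$ prime to $t$, and has reduction $0$ when $n$ is moreover a product of two distinct primes.

\begin{lem}\label{lem_one}
Let $(t,\varpi)$ be admissible. For a prime $q\nmid2t$, the reduction $\ov{a(tq)/\varpi}$ depends only on the class of $q$ for $\sim_t$. It vanishes if $q\sim_t-1$.
\end{lem}

\begin{proof}
Let $q\sim_tq'$. Choose a prime $r\nmid2t$ modulo which $q$, $q'$ and $-1$ are nonresidues. The cusp form
\[
h=\varpi^{-1}\sum_{\substack{(n,t)=1\\ (n/r)=-1}}a(tn)\ee(nz)
\]
has integral coefficients. Since $\theta\equiv1\pmod 2$, its reduction $\ov h=\ov{h\theta}$ lies in a space $\ov S(M)$ of weight $\ell+1$, with $M$ composed of the primes dividing $2tr$.

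Let $\Psi(\sigma)$ be the first coefficient of $T(\sigma)\ov h$. Then $\Psi(\mathrm{Frob}_q)=\ov{a(tq)/\varpi}$, and likewise for $q'$. By Chebotarev's theorem, any product $T(\sigma)T(\rho)$ equals $T_{q_1}T_{q_2}$ for two distinct primes $q_1,q_2\nmid M$. The first coefficient of $T_{q_1}T_{q_2}\ov h$ is the coefficient of $\ov h$ at $q_1q_2$, which vanishes by admissibility.

Now \eqref{eq_trace} gives $\Psi(\sigma\rho^2)=\Psi(\sigma)$. So $\Psi$ factors through the maximal multiquadratic extension unramified at the primes not dividing $2tr$. Its Galois group is $(\Z/8tr\Z)^\times$ modulo squares. The primes $q$ and $q'$ have the same image in this group. If $q\sim_t-1$, this is also the image of complex conjugation, at which $T$ vanishes.
\end{proof}

\begin{lem}\label{lem_two}
Let $p\nmid2t$ be a prime and let $(tp,\varpi)$ be admissible. Assume that $4a(t)/\varpi$ is integral, and that $2a(tn)/\varpi$ is integral for every nonsquare $n$ prime to $tp$. Put
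\[
\epsilon=\leg{(-1)^\ell t}{p},\qquad y=\epsilon p^{\ell-1}w_p-p^{2\ell-2}(p+1).
\]
Then $v(y)\geq2$, and $v(y)\geq3$ if $\leg tp=1$. Moreover, the following holds for primes $q,q'\nmid2tp$.
\begin{enumerate}
\item[(i)] If $q\sim_tq'$ and $\leg qp=-\leg{q'}p$, there is a prime $q''\sim_tpq$ such that
\[
\ov{a(tpq)/\varpi}+\ov{a(tpq')/\varpi}=\ov{2a(tq'')/\varpi}.
\]
\item[(ii)] If $q\sim_tp$, then $\ov{a(tpq)/\varpi}=\ov{ya(t)/\varpi}$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lem_hatada} gives $y\equiv(\epsilon p^{\ell-1}-1)(p+1)\pmod 8$. Both factors are even. The second is divisible by $4$ if $p\equiv3\pmod 4$. The first is divisible by $4$ if $p\equiv1\pmod 4$ and $\leg tp=1$. This proves the assertions on $y$.

Put $c=w_p-\epsilon p^{\ell-1}$ and define $H(n)$ by
\[
\sum_{n\geq1}H(n)\ee(nz)=(U_p-cV_p)\sum_{(n,t)=1}a(tn)\ee(nz).
\]
For $n$ prime to $tp$, relation \eqref{eq_a} gives
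\begin{equation}\label{eq_H}
\begin{aligned}
H(n)&=a(tpn),\\
H(pn)&=\epsilon p^{\ell-1}\Bigl(1-\leg np\Bigr)a(tn),\\
H(p^2n)&=\epsilon p^{\ell-1}a(tpn),\\
H(p^3n)&=\Bigl(y+p^{2\ell-2}\Bigl(1-\leg np\Bigr)\Bigr)a(tn).
\end{aligned}
\end{equation}
For every $n$, it gives
\begin{equation}\label{eq_Hrec}
H(p^4n)=w_pH(p^2n)-p^{2\ell-1}H(n).
\end{equation}

Let $r\nmid2tp$ be a prime, to be chosen later, and put
\[
h=\varpi^{-1}\sum_{(n/r)=-1}H(n)\ee(nz).
\]
We claim that $h$ has integral coefficients. By \eqref{eq_Hrec}, it suffices to examine the four cases in \eqref{eq_H}. In the first and third, only nonsquare $n$ occur, and we use admissibility. In the second and fourth, the factor of $a(tn)$ is divisible by $2$, and by $4$ when $n$ is a square. The hypotheses of the lemma then give the claim.

The level of $h$ is divisible by $p$ exactly once. Its character is $\leg{4p}{\cdot}$ times a real character unramified at $p$. Hence $h(z)\theta(pz)$, which has the same reduction as $h$, has integral weight and a character unramified at $p$. We may thus apply \eqref{eq_inertia} and \eqref{eq_frob} to $\ov h$.

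Let $\Psi_0(\sigma)$ and $\Psi_1(\sigma)$ be the first coefficients of $T(\sigma)\ov h$ and $T(\sigma)U_p\ov h$. For a prime $u\nmid2tpr$, their values at $\mathrm{Frob}_u$ are the coefficients of $\ov h$ at $u$ and at $pu$. By Lemma~\ref{lem_one} and Chebotarev's theorem, $\Psi_0$ factors through the quotient $\Gamma$ of $(\Z/8tpr\Z)^\times$ by its squares.

(i) Choose $r$ with $\leg pr=1$ and $\leg qr=\leg{q'}r=-1$. Take an inertia element $\tau$ at $p$ whose image modulo $p$ is a nonresidue. Apply \eqref{eq_inertia} with $\sigma=\mathrm{Frob}_q\,\phi^{-1}$. The elements $\sigma\phi$ and $\sigma\tau\phi$ have the same images in $\Gamma$ as $q$ and $q'$, so
\[
\ov{a(tpq)/\varpi}+\ov{a(tpq')/\varpi}=\Psi_1(\sigma\tau)+\Psi_1(\sigma).
\]
Represent $\sigma$ and $\sigma\tau$ by Frobenius elements of two primes, in a finite Galois extension through which $T$ factors and which contains the $8tpr$-th roots of unity. Both primes are congruent to $qp^{-1}$ modulo $8tr$. Exactly one of them, say $q''$, is a nonresidue modulo $p$. By the second line of \eqref{eq_H}, the prime $q''$ contributes $\ov{2a(tq'')/\varpi}$ and the other contributes $0$.

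(ii) Choose $r$ with $\leg pr=\leg qr=-1$, and choose the lift $\phi$ with the same image in $\Gamma$ as $q$. Since $\ov{w_p}=0$, formula \eqref{eq_Hrec} gives $U_p^4\ov h=\ov h$. Applying \eqref{eq_frob} to $U_p^3\ov h$, we get $T(\phi)\ov h=(U_p+U_p^3)\ov h$. Therefore
\[
\ov{a(tpq)/\varpi}=\Psi_0(\phi)=\ov{(H(p)+H(p^3))/\varpi}=\ov{ya(t)/\varpi}.\qedhere
\]
\end{proof}

\subsection{One factor $2$ for each prime}

For $j\geq1$, let $m_j\leq\infty$ be the minimum of $v(a(t))$ over the $t$ with $\omega(t)=j$. Then $v(a(n))\geq m_j$ whenever the squarefree part of $n$ has $j$ prime factors.

\begin{lem}\label{lem_five}
Let $k\geq5$, $j=\omega(t)+k$ and $m=v(\varpi)$. Assume that
\[
m_i\geq m\quad(i\geq j),\qquad m_{j-1}>m-1,\qquad m_{j-2}>m-2.
\]
Assume also that $v(a(tn))>m$ for every squarefree $n$ prime to $t$ with $\omega(n)=k+1$. Then the same inequality holds when $\omega(n)=k$.
\end{lem}

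\begin{proof}
We may take $n$ odd. Two of its $k\geq5$ prime factors, say $p$ and $q$, are congruent modulo $8$. Put $u=tn/q$. The pair $(u,\varpi)$ is admissible, and the hypotheses of Lemma~\ref{lem_two} hold for each factorization $u=(u/p')\cdot p'$ with $p'$ prime.

Since $m_{j-1}>m-1$, the right-hand side in Lemma~\ref{lem_two}(i) is $0$. We can therefore alter the symbols $\leg q{p'}$, for $p'\mid u$, one at a time without changing $\ov{a(uq)/\varpi}$. So we may assume that $q\sim_{u/p}p$. Lemma~\ref{lem_two}(ii) and the inequality $m_{j-2}>m-2$ then give $\ov{a(uq)/\varpi}=0$.
\end{proof}

\begin{prop}\label{prop_lower}
For every $j\geq1$, we have $m_j-j\geq\min_{1\leq i\leq4}(m_i-i)$.
\end{prop}

\begin{proof}
We first show that $m_j\to\infty$. Otherwise, by discreteness, there are $m$ and $j_0$ such that $m_j\geq m$ for $j\geq j_0$, with equality infinitely often. Let $v(\varpi)=m$. We can find $t$ with $\omega(t)\geq j_0$ and five distinct primes $q_i\nmid2t$ such that $v(a(tq_1\cdots q_5))=m$.

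The form $h=\varpi^{-1}\sum_{(n,t)=1}a(tn)\ee(nz)$ has integral coefficients, and $\ov h=\ov{h\theta}$ lies in a space $\ov S(M)$ with $M$ composed of the primes dividing $2t$. For a prime $q\nmid2t$, the operator $T_q^2=(U_q+V_q)^2$ sends a sequence $\beta(n)$ in $\F$ to
\[
\beta(q^2n)+\mathbf 1_{q\nmid n}\,\beta(n)+\beta(n/q^2).
\]
So \eqref{eq_a} gives $T_q^2\ov h=\ov{w_q}\,\ov h=0$. The operators $T_q$ commute, and only finitely many of them are distinct on $\ov S(M)$. Hence every sufficiently long product of them kills $\ov h$.

It follows that there is a largest $k$ such that $v(a(tn))=m$ for some squarefree $n$ prime to $t$ with $\omega(n)=k$. We have $k\geq5$, which contradicts Lemma~\ref{lem_five}. Thus $m_j\to\infty$.

Suppose now that the proposition fails, and let $j\geq5$ be the least counterexample. Let $k\geq j$ be the last index at which $m_i$ attains its minimum over $i\geq j$. Then $m_i>m_k$ for $i>k$, and $m_i-i>m_k-k$ for $1\leq i<k$. Lemma~\ref{lem_five}, applied with $t=1$ and $m=m_k$, gives the contradiction $m_k>m_k$.
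\end{proof}

\subsection{Conclusion}

Since $a$ is not identically zero, Proposition~\ref{prop_lower} shows that $\inf_j(m_j-j)$ is finite and attained. Let $\varpi_0$ have this valuation, and put
\[
A(t)=\ov{a(t)/(2^{\omega(t)}\varpi_0)}\in\F.
\]
The function $A$ is not identically zero, and it is supported on $t\equiv b\pmod 8$.

For every $t$, Lemma~\ref{lem_one} applies with $\varpi=2^{\omega(t)+1}\varpi_0$. It gives (R0), and (R1) for $q\sim_t-1$. Lemma~\ref{lem_two} applies with $\varpi=2^{\omega(t)+2}\varpi_0$. Its first part, together with (R0), gives (R2). Its second part reads
\[
A(tpq)=\ov{y/4}\,A(t)\qquad(q\sim_tp),
\]
which gives (R3). The right-hand side does not depend on $\leg qp$. Taking $q\sim_tq'\sim_tp$ in (R2), we deduce that $A(tq'')=0$ for $q''\sim_t1$. This completes (R1).

By Lemma~\ref{lem_unique}, we have $A(t)=\alpha R(t)$ for $t\equiv b\pmod 8$, and $\alpha\neq0$. Hence $\wh\g(4^et)=a(t)\neq0$ for every such $t$ with $R(t)=1$. With Lemma~\ref{lem_density}, this proves Theorem~\ref{thm3}.

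Finally, let $\f\in\cush$ be real and nonzero, and decompose it as in Section~\ref{sec_thm2}. Theorem~\ref{thm3}, applied to $\f_1$, shows that $W(n)\neq0$ on a set of positive lower density. Proposition~\ref{prop_signs} gives $\cS_\f(x)\gg_\f x$. Each term takes part in at most two sign changes, so $\cN_\f^\pm(x)\geq\cS_\f(x)/2$. This proves Theorem~\ref{thm1}.

\end{document}
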